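\documentclass[a4paper,oneside,11pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Sph}{\mathbf{S}}
\newcommand{\Ein}{\mathbf{Ein}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
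\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Jo}{\mathfrak{J}_0}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\TT}{\mathsf{T}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\OO}{O}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Conformal actions of simple Lie groups]{Conformal actions of simple Lie groups on compact pseudo-Riemannian manifolds: embedding and flatness}
\author{Claude}
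\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a non-compact simple Lie group with Lie algebra $\g$ act conformally on a compact pseudo-Riemannian manifold of signature $(p,q)$, $p+q\geq 3$. We prove that $\g$ embeds into $\so(p+1,q+1)$, and that the manifold is conformally flat unless $\g$ embeds into $\so(p,q)$. This determines the optimal index of every such group and gives conformal flatness in that index, including the case of $F_4^{-20}$ left open by Pecastaing. For $\Sp(r,s)$, $\SU(r,s)$ and $F_4^{-20}$, we classify the manifolds of optimal index. The embedding answers a question of Melnick and Neusser for conformal structures. We also find the optimal Levi index for CR actions of $F_4^{-20}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a compact connected pseudo-Riemannian manifold of signature $(p,q)$, with $p+q\geq 3$, and let $G$ be a connected non-compact simple Lie group acting non-trivially on $M$. If the action is isometric, Zimmer's embedding theorem \cite{Z1} says that $\g$ embeds into $\so(p,q)$. For conformal actions, the model is the Einstein Universe $\Ein^{p,q}$, the space of isotropic lines of $\R^{p+1,q+1}$, and one hopes for an embedding into $\so(p+1,q+1)$. Zimmer's proof does not give it, because $G$ need not preserve any finite measure.

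Several families of groups have been understood separately. The real rank of $G$ is at most $\min(p,q)+1$ \cite{Z2}, and the case of equality was described by Bader--Nevo \cite{BN} and Frances--Zeghib \cite{FZ}; see \cite{BFM} for general Cartan geometries. In rank $1$, Pecastaing \cite{P1} computed the \emph{optimal index} of $G$, that is, the least possible value of $\min(p,q)$. It is $3$ for $\Sp(1,k)$, $k\geq2$, and $9$ for $F_4^{-20}$. He proved conformal flatness in optimal index for $\Sp(1,k)$ and $\SU(1,k)$ (see also \cite{P2}), and left it open for $F_4^{-20}$. He also obtained the expected embedding in Lorentzian signature.

More recently, Melnick and Neusser \cite[Theorem 1.3]{MN} proved that $\min(p,q)\geq 2r-1$ for $\SU(r,s)$, $r<s$. In the case of equality, they identified $M$ with the universal cover of $\Ein^{p,q}$, provided that it is real-analytic and simply connected. They ask whether a simple group of automorphisms of a compact parabolic geometry always embeds locally into the model group \cite[Question 1.4]{MN}. For transitive essential actions of semi-simple groups, conformal flatness is due to Belraouti, Deffaf and Zeghib \cite{BDZ}.

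This article treats all non-compact simple groups at once, for smooth metrics, with no assumption on the fundamental group or on the orbits.

\subsection{Main results}

In the statements below, $G$ and $(M,g)$ are as above.

\begin{theorem}\label{thm:main}
Assume that $G$ acts conformally and non-trivially on $(M,g)$. Then:
\begin{enumerate}
\item $\g$ embeds into $\so(p+1,q+1)$;
\item if $\g$ does not embed into $\so(p,q)$, then $(M,g)$ is conformally flat.
\end{enumerate}
\end{theorem}

So, up to local isomorphism, the groups $G$ which act in signature $(p,q)$ are exactly those which act on $\Ein^{p,q}$. Let $i(\g)$ be the least value of $\min(a,b)$ over all embeddings $\g\hookrightarrow\so(a,b)$.

\begin{corollary}\label{cor:index}
The optimal index of $G$ is $i(\g)-1$. Every compact manifold of this index on which $G$ acts conformally and non-trivially is conformally flat.
\end{corollary}

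For example, the optimal index is $m-1$ for $\SL(m,\R)$, $m\geq5$, and $119$ for the split form of $E_8$ (Remark \ref{rem:split}).

We view $\Sph^p\times\Sph^q$ as the space of isotropic rays of $\R^{p+1,q+1}$. When $M$ is conformally flat, its developing map $\widetilde M\to\Sph^p\times\Sph^q$ is equivariant with respect to a representation $\rho:\g\to\so(p+1,q+1)$, by Liouville's theorem.

\begin{theorem}\label{thm:complete}
In case (2) of Theorem \ref{thm:main}, assume that $\rho$ preserves no non-zero totally isotropic subspace. This is automatic if $G$ has real rank $1$. Then the centralizer $C$ of $\rho(\g)$ in $\OO(p+1,q+1)$ is compact, it contains the holonomy group of $M$, and $\widetilde M$ is conformally equivalent to the universal cover of $\Ein^{p,q}$.
\end{theorem}

This leads to complete lists. In the following table, $U$ is a real $\g$-module with an invariant quadratic form of signature $(p_0+1,q_0+1)$, and $Z$ is its group of unit scalars. We write $\Jo$ for the $26$-dimensional module of traceless elements of the Albert algebra.
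\[
\begin{array}{|l|c|c|c|}
\hline
\g & U & (p_0,q_0) & Z\\
\hline
\su(r,s),\ 2\leq r\leq s,\ s\geq3 & \C^{r,s} & (2r-1,2s-1) & \mathrm{U}(1)\\
\fsp(r,s),\ 1\leq r\leq s,\ s\geq2 & \HH^{r,s} & (4r-1,4s-1) & \Sp(1)\\
\ff_4^{-20} & \Jo & (9,15) & \{\pm1\}\\
\hline
\end{array}
\]

\begin{theorem}\label{thm:list}
Let $\g$ be in the table, and let $G$ act conformally and non-trivially on $(M,g)$, with $p\leq q$. Then $p\geq p_0$. If $p=p_0$, then $q\geq q_0$ and $M$ is conformally and $\g$-equivariantly diffeomorphic to
\[
\Gamma\backslash(\Sph^p\times\Sph^q),\qquad \Gamma=\{(z,\chi(z)) : z\in\Lambda\}.
\]
Here $\Sph^p\times\Sph^q$ is the space of isotropic rays of $U\oplus\R^{0,q-q_0}$, the group $\Lambda<Z$ is finite, and $\chi:\Lambda\to\OO(q-q_0)$ is a homomorphism. All pairs $(\Lambda,\chi)$ occur.
\end{theorem}

Thus a compact manifold of index $9$ with a conformal action of $F_4^{-20}$ is $\Sph^9\times\Sph^q$, $q\geq15$, or its quotient by an involution. For $\Sp(1,k)$, the local conclusion of \cite{P1} becomes a global one. For $\SU(r,s)$, the analyticity and the simple connectedness assumed in \cite{MN} are removed.

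\subsection{Relations with CR geometry and other parabolic geometries}

Part of the argument is not specific to conformal structures. It reduces the question of \cite{MN}, for non-compact groups, to locally free actions.

\begin{theorem}\label{thm:parabolic}
Let $G$ act non-trivially by automorphisms on a compact connected parabolic geometry modeled on $(\fl,P)$. If some point has a non-discrete stabilizer, then $\g$ embeds into $\fl$.
\end{theorem}

For CR actions of $F_4^{-20}$, the Fefferman fibration is used in \cite{P1} to bound the Levi index below by $4$, and the optimality of this bound is left open. The correct value is $9$.

\begin{corollary}\label{cor:CR}
Let $F_4^{-20}$ act non-trivially on a compact connected partially integrable almost CR manifold of hypersurface type, whose Levi form is non-degenerate of signature $(p,q)$. Then $\min(p,q)\geq9$, and this bound is attained.
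\end{corollary}

\subsection{Organization of the article}

At each point $x$, the Cartan connection gives a linear map $\iota_x:\g\to\so(p+1,q+1)$, defined up to conjugacy. This map is the main object of \cite{BFM}. Because of the curvature, it need not be a homomorphism. Our starting point is that the multilinear forms $\Tr(\iota_x(X_1)\cdots\iota_x(X_k))$ are nevertheless $\Ad(G)$-invariant, since $M$ is compact.

After the preliminaries of Section \ref{s:background}, we use these traces in Section \ref{s:traces} to correct $\iota_x$ into a smooth equivariant field of homomorphisms. Section \ref{s:flat} derives conformal flatness from this field, and proves Theorem \ref{thm:complete}. Section \ref{s:examples} contains the proofs of Theorem \ref{thm:list} and Corollary \ref{cor:CR}, and examples showing the limits of the statements.

\subsection*{Conventions and notations}

Everything is smooth. We replace $G$ by its universal cover, so that $\g$-modules are $G$-modules. They are finite-dimensional, and real unless otherwise stated. A module is \emph{orthogonal} if it has an invariant non-degenerate symmetric form. Isotropic subspaces are totally isotropic. For $X\in\g$ we put $X(x)=\frac{d}{dt}\big|_{t=0}e^{tX}x$, and $\g_x=\{X : X(x)=0\}$.

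We fix a restricted root-space decomposition $\g=\g_0\oplus\bigoplus_\alpha\g_\alpha$, with $\g_0=\fa\oplus\fm$. We put $\fn=\bigoplus_{\alpha>0}\g_\alpha$, and $S$ is the connected subgroup with Lie algebra $\fs=\fa\oplus\fn$.

\section{Background and general observations}\label{s:background}

\subsection{Equivariant maps}

The next two lemmas are classical. The second one is the form of Borel's density theorem which underlies \cite{Z2,BN,P1}.

\begin{lemma}\label{lem:bounded}
In a $G$-module $E$, a vector which has a bounded orbit, or which is fixed by $S$, is fixed by $G$. Hence a continuous equivariant map $M\to E$ takes $G$-fixed values, and is constant on orbit closures.
\end{lemma}

\begin{proof}
If $X$ is a root vector, then $t\mapsto e^{tX}v$ is polynomial, so it is constant when it is bounded. Root vectors generate $\g$. An $S$-fixed vector has a compact orbit, by the Iwasawa decomposition of the image of $G$ in $\mathrm{GL}(E)$.
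\end{proof}

\begin{lemma}\label{lem:borel}
Let $f_i:M\to\Gr(E_i)$ be finitely many equivariant Borel maps, where $\Gr(E_i)$ is the set of all subspaces of a $G$-module $E_i$. Every non-empty compact invariant subset of $M$ contains a point $x$ such that all the $f_i(x)$ are $S$-invariant.
\end{lemma}

\begin{proof}
The subset carries an $S$-invariant probability measure, as $S$ is amenable. An element $X$ of $\fa$ or of $\fn$ is $\R$-diagonalizable or nilpotent on $\Lambda^kE_i$. So every trajectory of $e^{tX}$ in $\Gr(E_i)$ converges as $t\to+\infty$, and recurrent points are fixed. Apply Poincar\'e's recurrence theorem to the image measures, for $X$ in a basis of $\fa$ and in a basis of $\fn$.
\end{proof}

\subsection{The tractor bundle}\label{ss:tractor}

We refer to \cite{CS} for this material. Let $V=\R^{p+1,q+1}$ and $\fo=\so(V)$, and let $P<\OO(V)$ be the stabilizer of an isotropic ray. The conformal structure defines a principal $P$-bundle $\widehat M\to M$ with a normal Cartan connection $\omega:T\widehat M\to\fo$. The action of $G$ lifts to $\widehat M$ and preserves $\omega$.

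The tractor bundle $\cT=\widehat M\times_PV$ carries a metric, an isotropic line subbundle $\cL$ and a metric connection $\nabla$, all of them $G$-invariant. Let $\cA=\so(\cT)$. There is a natural projection
\[
\pi:\cA\to\Hom(\cL,\cL^\perp/\cL)\simeq TM,
\]
whose kernel is the stabilizer of $\cL$. For an isotropic line $\ell\subset V$, put $\fu(\ell)=\ell\wedge\ell^\perp\subset\Lambda^2V=\fo$. This is the orthogonal of the stabilizer of $\ell$ for the trace form. So the transpose of $\pi$ identifies $T_x^*M$ with $\fu(\cL_x)\subset\cA_x$. In particular, the curvature $\kappa$ of $\nabla$ is a $G$-invariant section of
\[
\Lambda^2T^*M\otimes\cA\ \subset\ \fu(\cL)\otimes\cA\otimes\cA .
\]
It vanishes on an open set if and only if this set is conformally flat.

Each $X\in\g$ defines a vector field $\widehat X$ on $\widehat M$, and the function $\omega(\widehat X)$ is a section $\iota(X)$ of $\cA$. The linear map $\iota_x:\g\to\cA_x$ is injective, because a vector field preserving $\omega$ is determined by its value at one point. For $\gamma\in G$, we have
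\begin{equation}\label{eq:equiv}
\pi(\iota_x(X))=X(x),\qquad \iota_{\gamma x}(\Ad(\gamma)X)=\gamma\,\iota_x(X)\,\gamma^{-1}.
\end{equation}
If $X\in\g_x$, then $e^{tX}$ acts on $\cT_x$ as $\exp(t\iota_x(X))$. Differentiating \eqref{eq:equiv} gives
\begin{equation}\label{eq:bracket}
[\iota_x(X),\iota_x(Y)]=\iota_x([X,Y])\qquad\text{for } X\in\g_x,\ Y\in\g.
\end{equation}
Finally, a section $s$ of $\cA$ is an equivariant function on $\widehat M$, and $\nabla_Xs=\widehat X\cdot s+[\omega(\widehat X),s]$. Therefore the action of $G$ on sections satisfies
\begin{equation}\label{eq:lie}
\tfrac{d}{dt}\big|_{t=0}\,(e^{tX})_*s=-\nabla_Xs+[\iota(X),s].
\end{equation}

\subsection{Existence of singular orbits}

Theorem \ref{thm:main} is obvious if $\g$ embeds into $\so(p,q)$. Until the end of Section \ref{s:flat}, except in Section \ref{ss:pointwise}, we assume that
\begin{equation}\label{H}
\g\text{ does not embed into }\so(p,q).\tag{H}
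\end{equation}

\begin{lemma}\label{lem:singular}
Every orbit closure contains a point $x$ such that $\g_x$ is non-zero and $\Ad(S)$-invariant.
\end{lemma}

\begin{proof}
Let $b_x(X,Y)=g_x(X(x),Y(x))$. Lemma \ref{lem:borel} gives a point $x$ of the orbit closure at which $\g_x$ and $\R b_x\subset S^2\g^*$ are $S$-invariant. Suppose that $\g_x=0$, so that $(\g,b_x)$ embeds isometrically into $T_xM$.

If $b_x$ is non-zero and $S$-fixed, then it is $G$-fixed, hence non-degenerate. The adjoint representation then contradicts \eqref{H}.

Otherwise, $b_x$ is zero or has a non-zero $\fa$-weight. In both cases there is $\delta\in\fa^*\setminus\{0\}$ such that $b_x(\g_\alpha,\g_{\alpha'})=0$ whenever $\alpha+\alpha'\neq\delta$, where $\alpha,\alpha'$ are roots or $0$. Choose a regular $H\in\fa$ with $\delta(H)<0$. Then $\g_0\oplus\bigoplus_{\alpha(H)>0}\g_\alpha$ is isotropic, so $\min(p,q)\geq\dim\g_0+\dim\fn$. The Killing form has signature $(\dim\fm+\dim\fn,\ \dim\fa+\dim\fn)$, so the adjoint representation contradicts \eqref{H} again.
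\end{proof}

\section{Trace invariants and the embedding theorem}\label{s:traces}

The traces of products of a family of matrices determine its semi-simplification (see \cite{Pr}). The following construction is an elementary version of this principle.

\subsection{The embedding at a singular point}\label{ss:pointwise}

Let $\TT$ be the unital tensor algebra of the vector space $\g$. The group $G$ acts on it by automorphisms. Extend $\iota_x$ to an algebra homomorphism $\TT\to\End(\cT_x)$, and put
\[
\tau_x(a)=\Tr\iota_x(a),\qquad J_x=\{a\in\TT : \tau_x(ab)=0\text{ for all }b\in\TT\}.
\]
For each $k$, the map $x\mapsto\tau_x|_{\g^{\otimes k}}$ is continuous and equivariant by \eqref{eq:equiv}. By Lemma \ref{lem:bounded}, \emph{each $\tau_x$ is $G$-invariant, and $x\mapsto\tau_x$ is constant on orbit closures}.

So $J_x$ is a $G$-invariant two-sided ideal. It contains $\Ker\iota_x$, and thus has finite codimension. If $a\in J_x$, all positive powers of $\iota_x(a)$ are traceless, so $\iota_x(a)$ is nilpotent. An associative algebra of nilpotent matrices is strictly triangular in some basis. Hence $\iota_x(J_x^d)=0$, where $d$ is the rank of $\cT$.

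\begin{lemma}\label{lem:hom}
If $\g_x$ is non-zero and $\Ad(S)$-invariant, then the natural map $\g\to\TT/J_x$ is an injective homomorphism of Lie algebras.
\end{lemma}

\begin{proof}
The subspace
\[
\{X\in\g : X\otimes Y-Y\otimes X-[X,Y]\in J_x\text{ for all }Y\in\g\}
\]
is $\Ad(G)$-invariant, because $J_x$ is. It contains $\g_x$ by \eqref{eq:bracket}. As $\g$ is simple, it equals $\g$, and the map is a homomorphism. It remains to see that it is non-zero.

If $\g_x\subset\g_0$, then $[\fs,\g_x]\subset\g_x\cap\fn=0$, and $\g_x$ is central by Lemma \ref{lem:bounded}. This is impossible. Being $\ad(\fa)$-invariant, $\g_x$ therefore contains a non-zero root vector $X\in\g_\alpha$. Take $H\in\fa$ with $\alpha(H)=1$. By \eqref{eq:bracket}, $[\iota_x(H),\iota_x(X)]=\iota_x(X)\neq0$. So $\iota_x(H)$ is not nilpotent, and $H\notin J_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1) and of Theorem \ref{thm:parabolic}]
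For the first statement we may assume \eqref{H}, and take $x$ as in Lemma \ref{lem:singular}. The algebra homomorphism $\iota_x(\TT)\to\TT/J_x$ maps the Lie subalgebra of $\cA_x$ generated by $\iota_x(\g)$ onto a copy of $\g$. By Levi's theorem, $\g$ embeds into $\cA_x\simeq\so(p+1,q+1)$.

For a parabolic geometry, define $\iota$ in the same way, and let $\iota(X)$ act by the adjoint representation on $\cT=\widehat M\times_P\fl$. This representation of $\fl$ is faithful. The above arguments used only the injectivity of $\iota_x$, its equivariance and \eqref{eq:bracket}, which all remain true. The set $\{x : \g_x\neq0\}$ is compact, invariant and non-empty, so Lemma \ref{lem:borel} provides a point to which Lemma \ref{lem:hom} applies. We conclude as before.
\end{proof}

\subsection{An equivariant field of homomorphisms}

\begin{proposition}\label{prop:rho}
There are injective homomorphisms $\rho_x:\g\to\cA_x$, depending smoothly on $x\in M$, such that
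\[
\rho_{\gamma x}(\Ad(\gamma)X)=\gamma\,\rho_x(X)\,\gamma^{-1}.
\]
If $\iota_x$ is a homomorphism, then $\rho_x=\iota_x$.
\end{proposition}

\begin{proof}
As $\tau_x$ is constant on orbit closures, Lemmas \ref{lem:singular} and \ref{lem:hom} show that $\g\to\TT/J_x$ is an injective homomorphism for \emph{every} $x$. Thus
\[
\bigoplus_{k\geq0}\iota_x(J_x^k)\cT_x\,/\,\iota_x(J_x^{k+1})\cT_x
\]
is a $d$-dimensional $\g$-module, on which $a\in\TT$ has trace $\tau_x(a)$. There are finitely many such modules up to isomorphism, so $x\mapsto\tau_x$ takes finitely many values. By continuity it is constant. We write $J=J_x$.

The algebra $\TT/J^d$ is finite-dimensional. Indeed, a left ideal of finite codimension in a finitely generated algebra is finitely generated. So, by induction, each $J^k/J^{k+1}$ is a finitely generated $\TT/J$-module.

Let $\ff$ be the Lie subalgebra of $\TT/J^d$ generated by $\g$. The group $G$ acts on $\ff$ by automorphisms. Reduction modulo $J$ is an equivariant surjection $\ff\to\g$, whose kernel $\fr$ is nilpotent. We claim that it has an equivariant section $\sigma:\g\to\ff$ which is a homomorphism (compare \cite{Mo}). To see this, use the derivative of the $G$-action to form $\g\ltimes\ff$. The radical of this Lie algebra is $\fr$, since $\g\ltimes_{\ad}\g$ is semi-simple. By Malcev's theorem, the first factor $\g$ lies in a Levi subalgebra $\fl$. Then $\fl\cap\ff$ is a $\g$-invariant subalgebra complementary to $\fr$ in $\ff$, which proves the claim.

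Each $\iota_x$ factors through $\TT/J^d$ and maps $\ff$ into $\cA_x$. Put $\rho_x=\iota_x\circ\sigma$. This is a homomorphism, it is polynomial in $\iota_x$, and it is equivariant. If $\rho_x(X)=0$, then $\sigma(X)\in J/J^d$, so $X=0$. Finally, $\sigma(X)$ is a Lie polynomial in elements of $\g$ whose value in $\g$ is $X$. This gives the last assertion.
\end{proof}

Since $H^1(\g,\fo)=0$ for every homomorphism $\g\to\fo$, the $\OO(V)$-conjugacy classes in the variety of homomorphisms are open \cite{NR}, hence also closed. As $M$ is connected, all the $\rho_x$ are isometrically conjugate to a single $\rho:\g\to\fo$. From now on, $V$ and $\fo$ are $G$-modules through $\rho$. Let $C$ be the centralizer of $\rho(\g)$ in $\OO(V)$, and $\fc$ its Lie algebra. Then
\[
Q=\{\text{isometries }u:V\to\cT_x\ :\ x\in M,\ \rho_x(X)=u\rho(X)u^{-1}\text{ for all }X\}
\]
is a smooth principal $C$-bundle over $M$. The formula
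\[
\gamma*u=\gamma\circ u\circ\rho(\gamma)^{-1}
\]
defines an action of $G$ on $Q$, which covers the action on $M$ and commutes with $C$. In other words, the cocycle of the action on $\cT$ is the product of $\rho$ and of a $C$-valued cocycle. This resembles the conclusion of Zimmer's cocycle superrigidity, although $C$ need not be compact.

A $G$-invariant section $\Theta$ of $\cA^{\otimes k}$ gives a map $Q\to\fo^{\otimes k}$, $\Theta(u)=u^{-1}\cdot\Theta_x$, which satisfies
\begin{equation}\label{eq:Q}
\Theta(\gamma*u\,c)=\gamma\, c^{-1}\cdot\Theta(u)\qquad(\gamma\in G,\ c\in C).
\end{equation}

\section{Conformal flatness}\label{s:flat}

\subsection{The module $V$}

\begin{lemma}\label{lem:noline}
The group $G$ preserves no isotropic line of $V$. If $\ell\subset V$ is an isotropic line and $k\geq 0$, then $\fu(\ell)\otimes\fo^{\otimes k}$ contains no non-zero $G$-fixed tensor.
\end{lemma}

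\begin{proof}
The stabilizer of $\ell$ in $\fo$ maps to $\so(\ell^\perp/\ell)\simeq\so(p,q)$ with solvable kernel. So the first assertion follows from \eqref{H}.

The contractions of a non-zero fixed tensor with $(\fo^*)^{\otimes k}$ form a non-zero $G$-invariant subspace $F\subset\fu(\ell)$. Let $\ell=\R v$. A non-zero element $v\wedge w$ of $F$ is an endomorphism of $V$ with image $\R v\oplus\R w$. The intersection $\Pi$ of these images is $G$-invariant, so $\Pi\neq\ell$. Thus $\Pi$ is a plane with $\ell\subset\Pi\subset\ell^\perp$. Its radical is invariant and contains $\ell$, so $\Pi$ is isotropic. Hence $\min(p,q)\geq1$. As $p+q\geq3$, hypothesis \eqref{H} gives $\g\not\simeq\fsl(2,\R)$. So $\g$ acts trivially on the plane $\Pi$ and preserves $\ell$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:types}
We have an orthogonal decomposition $V=V_1\oplus V_0$, where $V_0$ is a trivial module on which the form is definite, and one of the following holds.
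\begin{itemize}
\item[(I)] $V_1$ is irreducible, and $C$ is compact.
\item[(IIa)] $V_1=W\oplus W^*$, both summands are irreducible and isotropic, and $W\not\simeq W^*$.
\item[(IIb)] The same holds with $W\simeq W^*$. Then $\D=\End_\g(W)$ is $\R$ or $\C$, and $\fc=\fsl(2,\D)\oplus\so(V_0)$.
\end{itemize}
In cases (I) and (IIa), $\fc$ contains no non-zero nilpotent endomorphism. In cases (IIa) and (IIb), $\g$ has real rank at least $2$. In all cases, every homomorphism $\g\to\fc$ is zero.
\end{lemma}

\begin{proof}
The space $V_0$ of fixed vectors is definite by Lemma \ref{lem:noline}. Let $V_1=V_0^\perp$, and let $W\subset V_1$ be irreducible. If $W$ is non-degenerate, put $V'=W$. If not, $W$ is isotropic, and complete reducibility gives a non-degenerate submodule $V'=W\oplus W^*$ of $V_1$ with isotropic summands. If $V'\neq V_1$, then $V'^\perp$ is a non-trivial module. It is indefinite because $\g$ is non-compact, so $\g\hookrightarrow\so(V')\subset\so(p,q)$. Therefore $V'=V_1$.

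In case (I), the restriction of $C$ to $V_1$ lies in the unit sphere of the division algebra $\End_\g(V_1)$. So $C$ is compact. In case (IIa), $\End_\g(V_1)$ is a product of two division algebras. This gives the assertion on nilpotent elements.

In cases (IIa) and (IIb), we have $\dim W\leq\min(p,q)+1$. A non-trivial orthogonal module of dimension at most $\dim W$ would be indefinite, so it would have signature $(a,b)$ with $a,b\leq\min(p,q)$. By \eqref{H}, there is no such module. Now, for the rank $1$ algebras other than $\fsl(2,\R)$, the least dimension of a non-trivial real module is attained by an orthogonal one: $\R^{1,k}$ ($k\geq3$), $\C^{1,k}$ or $\HH^{1,k}$ ($k\geq2$), or $\Jo$. Moreover $\fsl(2,\R)$ is excluded, since $\min(p,q)\geq1$. So the rank is at least $2$.

In case (IIb), $W$ is not orthogonal by the previous paragraph, so all its invariant bilinear forms are skew. Let $\eta$ be a non-zero one. For $z\in\D$, the form $\eta(z\,\cdot,\cdot)$ is skew, which means that $z$ is self-adjoint for $\eta$. Taking adjoints reverses products, so $\D$ is commutative. We can identify $V_1$ with $W\oplus W$, endowed with the form $\eta(w_1,w_2')-\eta(w_2,w_1')$. A $2\times2$ matrix over $\D$ is skew for this form if and only if it is traceless. This determines $\fc$.

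The last assertion follows from the absence of nilpotent elements in cases (I) and (IIa), and from a comparison of real ranks in case (IIb).
\end{proof}

\subsection{Invariant tensors}

The group $C$ is the group of real points of a reductive algebraic group. We use two facts on its real algebraic representations. First, every orbit closure contains a closed orbit \cite{RS}. Second, a common level set of all invariant polynomials contains only finitely many closed orbits. Indeed, a closed real orbit lies in a closed complex orbit \cite{Bi}, invariant polynomials separate closed complex orbits, and the real points of such an orbit form finitely many real orbits \cite{BHC}.

\begin{lemma}\label{lem:fixed}
Let $E$ be a $(G\times C)$-module which is algebraic as a $C$-module, and let $\Theta:Q\to E$ be a continuous map satisfying \eqref{eq:Q}. For every $u\in Q$, the closure of $C\cdot\Theta(u)$ contains a $G$-fixed vector.
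\end{lemma}

\begin{proof}
The $C$-invariant polynomials of degree at most $k$ on $E$ form a $G$-module $\mathcal P_k$. Evaluation at $\Theta(u)$ defines a continuous equivariant map $M\to\mathcal P_k^*$. By Lemma \ref{lem:bounded}, $f(\gamma\Theta(u))=f(\Theta(u))$ for every $C$-invariant polynomial $f$ and every $\gamma\in G$.

Choose $e\in\overline{C\cdot\Theta(u)}$ such that $Ce$ is closed. As $f\circ\gamma$ is also $C$-invariant, $f(\gamma e)=f(\Theta(u))$. So the closed orbits $C\gamma e=\gamma Ce$ are finite in number. They cover the connected set $Ge$, whence $Ge\subset Ce$. The stabilizer of $e$ in $\g\oplus\fc$ therefore projects onto $\g$. By Levi's theorem, it contains the graph of a homomorphism $\g\to\fc$. This homomorphism is zero by Lemma \ref{lem:types}, so $G$ fixes $e$.
\end{proof}

\begin{corollary}\label{cor:null}
Let $\Theta$ be a continuous $G$-invariant section of $\fu(\cL)\otimes\cA^{\otimes k}$. Then $0\in\overline{C\cdot\Theta(u)}$ for every $u\in Q$.
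\end{corollary}

\begin{proof}
The union of the spaces $\fu(\ell)\otimes\fo^{\otimes k}$, $\ell\in\Ein^{p,q}$, is $C$-invariant and contains $\Theta(u)$. It is closed because $\Ein^{p,q}$ is compact. Its only $G$-fixed vector is $0$, by Lemma \ref{lem:noline}. Apply Lemma \ref{lem:fixed}.
\end{proof}

In case (I), the group $C$ is compact, so Corollary \ref{cor:null} gives $\kappa=0$. \emph{This proves Theorem \ref{thm:main}(2) in case (I), and in particular for all groups of rank $1$.}

In the next two subsections, we assume that we are in case (IIa) or (IIb). We follow the strategy of \cite{P1}, and look for a point with a conformally flat neighborhood in each orbit closure.

\subsection{A stable fixed point in every orbit closure}

We first compare $\iota$ and $\rho$. Write $\tilde\rho(X)$ for the section $x\mapsto\rho_x(X)$ of $\cA$. For $\xi\in T_xM$, the map $X\mapsto\nabla_\xi\tilde\rho(X)$ is a $1$-cocycle of $\g$ with values in the module $(\cA_x,\ad\circ\rho_x)$. By Whitehead's lemma, there is a unique $B(\xi)$ in the sum of the non-trivial irreducible submodules of $\cA_x$ such that
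\[
\nabla_\xi\tilde\rho(X)=[B(\xi),\rho_x(X)]\qquad\text{for all }X\in\g.
\]
The form $B$ is smooth, as one sees in a local section of $Q$. It is $G$-invariant by uniqueness. Let $\beta=B\circ\pi\in\End(\cA)$, and define $\mu_x:\g\to\cA_x$ by
\begin{equation}\label{eq:compare}
(1-\beta_x)\,\iota_x(X)=\rho_x(X)+\mu_x(X).
\end{equation}

\begin{lemma}\label{lem:nilpotent}
For every $x$, the endomorphism $\beta_x$ is nilpotent, and $\mu_x$ has rank at most $2$.
\end{lemma}

\begin{proof}
Under the identification $\End(\cA)\simeq\cA\otimes\cA$, the section $\beta$ lies in $\fu(\cL)\otimes\cA$. By Corollary \ref{cor:null}, a sequence of conjugates of $\beta_x$ tends to $0$. So $\beta_x$ is nilpotent.

We have $\gamma_*\tilde\rho(Y)=\tilde\rho(\Ad(\gamma)Y)$. Differentiating with \eqref{eq:lie}, we get
\[
[\rho_x(X),\rho_x(Y)]=[\iota_x(X)-B(X(x)),\ \rho_x(Y)].
\]
Since $B(X(x))=\beta_x\iota_x(X)$, this says that $\mu_x(X)$ commutes with $\rho_x(\g)$. So $\mu$ defines a map $Q\to\g^*\otimes\fc$ satisfying \eqref{eq:Q}, where $G$ acts trivially on $\fc$. This module has no non-zero $G$-fixed vector. By Lemma \ref{lem:fixed}, every $\mu_x(X)$ is nilpotent.

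In case (IIa), it follows that $\mu_x=0$. In case (IIb), $\mu_x(\g)$ is a real subspace of $\fsl(2,\D)$ on which the quadratic form $\det$ vanishes. Its $\D$-span is isotropic for $\det$, and so it is at most a $\D$-line.
\end{proof}

\begin{proposition}\label{prop:point}
Every orbit closure contains a point $x$ for which there is $H\in\fa\setminus\{0\}$ with the following properties: $\iota_x(H)=\rho_x(H)$, and $\cL_x$ lies in the eigenspace of the largest eigenvalue of $\rho_x(H)$. In particular $H(x)=0$.
\end{proposition}

\begin{proof}
For $u\in Q$ over $x$, the subspace $R_x=\End_\g(V)\cdot u^{-1}(\cL_x)$ of $V$ does not depend on $u$, and $R_{\gamma x}=\rho(\gamma)R_x$. By Lemma \ref{lem:borel}, we can choose $x$ in the given orbit closure so that $R_x$ and $\Ker\mu_x$ are $S$-invariant.

We claim that $\mu_x(\fa)=0$. Let $F$ be the orthogonal of $\Ker\mu_x$ for the Killing form. It is $\ad(\fs)$-invariant, and $\dim F\leq2$. If $F$ is not orthogonal to $\fa$, it contains an element $Y=H'+Y'$ with $H'\in\fa\setminus\{0\}$ and $Y'\in\fm$. As $\ad Y'$ has imaginary eigenvalues, $F$ then contains $[\g_\alpha,Y]=\g_\alpha$ for every positive root with $\alpha(H')\neq0$. There are at least two such roots, because the restricted root system is irreducible of rank at least $2$. So $\dim F\geq3$, a contradiction.

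Write $u^{-1}(\cL_x)=\R(w_1+w_2+v_0)$, with $w_1\in W$, $w_2\in W^*$ and $v_0\in V_0$. Let $\D=\End_\g(W)$. Recall that the vectors killed by $\fn$ in an irreducible module form its highest restricted weight space.

\emph{Case (IIa).} The space $R_x\cap W=\D w_1$ is $S$-invariant. If it is non-zero, it contains a non-zero vector killed by $\fn$. As $\D$ is a division algebra, $\fn w_1=0$. Likewise $\fn w_2=0$. Let $H$ be the coroot of the highest restricted root. It is dominant and conjugate to $-H$, so its largest eigenvalues on $W$ and on $W^*$ are equal.

\emph{Case (IIb).} Identify $W^*$ with $W$. The space $R_x\cap W=\D w_1+\D w_2$ is $S$-invariant, and its weight spaces are $\D$-subspaces. If it lies in the highest weight space $W_\lambda$, let $H\neq0$ be any dominant element. If not, it is the sum of a $\D$-line in $W_\lambda$ and of a $\D$-line of another weight. The second line is not killed by all simple root spaces, so its weight is $\lambda-\alpha$ with $\alpha$ simple. As the rank is at least $2$, we can choose a dominant $H\neq0$ with $\alpha(H)=0$.

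In both cases, $w_1+w_2$ lies in the eigenspace of the largest eigenvalue of $\rho(H)$. This eigenvalue is positive, so $w_1+w_2$ is isotropic. Then $v_0$ is isotropic too, and $v_0=0$. This proves the assertion on $\cL_x$.

It follows that $\pi(\rho_x(H))=0$, hence $\beta_x\rho_x(H)=0$. Now \eqref{eq:compare} gives $(1-\beta_x)(\iota_x(H)-\rho_x(H))=0$, and $1-\beta_x$ is invertible by Lemma \ref{lem:nilpotent}.
\end{proof}

\subsection{Conformal flatness near the fixed point}

Stable conformal flows were used to constrain the Weyl tensor in \cite{F1} and \cite{P1}. Here the bundle $Q$ lets us use all nearby conjugates of the flow at the same time.

\begin{proposition}\label{prop:flat}
If $x$ and $H$ are as in Proposition \ref{prop:point}, then $\kappa$ vanishes in a neighborhood of $x$.
\end{proposition}

\begin{proof}
Let $\hat x\in\widehat M$ lie over $x$, and let $A=\omega_{\hat x}(\widehat H)\in\fp$. This element is $\R$-diagonalizable. Choose an $\ad(A)$-invariant complement $\fq$ of $\fp$ in $\fo$. As $\fq\simeq\Hom(\cL_x,\cL_x^\perp/\cL_x)$, the eigenvalues of $\ad(A)$ on $\fq$ are non-positive. Let $\exp(\hat x,Y)$ be the image of $\hat x$ by the time-one flow of $\omega^{-1}(Y)$. For small $Y\in\fq$, its projection to $M$ defines a chart around $x$, and
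\[
e^{tH}\exp(\hat x,Y)=\exp(\hat xe^{tA},Y)=\exp(\hat x,\Ad(e^{tA})Y)\,e^{tA}.
\]
So the flow is linear in this chart, and $x$ has arbitrarily small open neighborhoods $\Omega$ with $e^H\Omega\subset\Omega$.

Fix a norm on $E=\fo^{\otimes3}$. Let $\varepsilon>0$ be smaller than every positive eigenvalue of $H$ on $E$. Let $E_{\leq0}$ be the sum of the eigenspaces of $H$ with non-positive eigenvalues. It is $C$-invariant.

Take a local section $s$ of $Q$ near $x$, and define $c(y)\in C$ by $e^H*s(y)=s(e^Hy)\,c(y)$. Since $e^H$ acts on $\cT_x$ as $\exp\rho_x(H)$, we have $c(x)=1$. Choose $\Omega$ as above, so small that $\kappa\circ s$ is bounded on $\Omega$, and that $c(y)^{-1}$ has operator norm at most $e^\varepsilon$ on $E$ for $y\in\Omega$. By \eqref{eq:Q}, for $y\in\Omega$ and $k\geq1$,
\[
e^{kH}\cdot\kappa(s(y))=c(y)^{-1}\cdots c(e^{(k-1)H}y)^{-1}\cdot\kappa(s(e^{kH}y))=O(e^{\varepsilon k}).
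\]
Therefore $\kappa(u)\in E_{\leq0}$ for every $u\in Q$ over $\Omega$.

Fix such a $u$. For $\gamma$ close to the identity, $\gamma*u$ still lies over $\Omega$, so $\gamma\cdot\kappa(u)\in E_{\leq0}$. By analyticity, the $G$-module generated by $\kappa(u)$ is contained in $E_{\leq0}$. On this module $H$ is diagonalizable and traceless, with non-positive eigenvalues. So $H$ acts trivially on it, and so does the simple algebra $\g$. Thus $\kappa(u)$ is $G$-fixed, and it is zero by Lemma \ref{lem:noline}.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
The support of $\kappa$ is closed and $G$-invariant. By Propositions \ref{prop:point} and \ref{prop:flat}, it contains no orbit closure. So it is empty.
\end{proof}

\subsection{Completeness}

The passage from a compact centralizer to completeness is the one used in \cite{FZ,BFM}.

\begin{proof}[Proof of Theorem \ref{thm:complete}]
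As $M$ is conformally flat, the developing map identifies its tractor bundle locally with that of the model, and $\iota_x$ with the representation given by Liouville's theorem. By the last assertion of Proposition \ref{prop:rho}, this representation is conjugate to our $\rho$, and we may assume that they are equal. By Lemma \ref{lem:types}, it preserves no non-zero isotropic subspace exactly in case (I), which is the only possible case in rank $1$. Then $C$ is compact.

Deck transformations preserve the lifts to $\widetilde M$ of the vector fields of $\g$. So the holonomy group lies in $C$, and preserves a Riemannian metric on $\Sph^p\times\Sph^q$. The pull-back of this metric to $\widetilde M$ descends to $M$, hence it is complete. Thus the developing map is a covering onto a component of $\Sph^p\times\Sph^q$.
\end{proof}

\section{Actions of $\SU(r,s)$, $\Sp(r,s)$ and $F_4^{-20}$}\label{s:examples}

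\subsection{Orthogonal modules of least index}

For a module $E$, let $\nu(E)$ be the number of weights of $E_\C$, with multiplicity, whose restriction to $\fa$ is non-zero. If $E$ is orthogonal of signature $(a,b)$, the positive eigenspaces of a generic $H\in\fa$ span an isotropic subspace, and so do the negative ones. Hence
\begin{equation}\label{eq:nu}
\nu(E)\leq2\min(a,b).
\end{equation}

\begin{lemma}\label{lem:modules}
Let $\g$, $U$ and $p_0$ be as in the table. Every non-trivial orthogonal module $E$ of index at most $p_0+1$ is the sum of $U$ and of a trivial module. Its index is exactly $p_0+1$.
\end{lemma}

\begin{proof}
The weights of a complex irreducible module include all dominant weights below the highest one, together with their Weyl conjugates. Also, every non-zero Weyl orbit contains a weight which is non-zero on $\fa$. So if the weights of $E_\C$ include those of $U_\C$, with multiplicity, and if $\nu(E)\leq\nu(U)$, then $E$ is the sum of $U$ and of a trivial module. Let $F$ be any non-trivial irreducible summand of $E_\C$. In the first two cases, put $m=r+s$.

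\emph{Case $\g=\su(r,s)$.} Here $m\geq5$ and $\nu(E)\leq4r=\nu(U)$. On $\fa$, the weights $\varepsilon_1,\dots,\varepsilon_r$ form a basis, $\varepsilon_{m+1-i}=-\varepsilon_i$ for $i\leq r$, and the other $\varepsilon_i$ vanish. The weights of $F$ include either all roots, or all weights of some $\Lambda^k\C^m$ with $1\leq k\leq m-1$. The roots would contribute $2r(2s-1)>4r$ to $\nu(E)$.

Suppose that $2\leq k\leq m-2$. The $k$-subsets containing exactly one of $1$ and $m$ contribute $2\binom{m-2}{k-1}\geq2(m-2)>2r$. If $m\neq2k$, then $F^*$ is another summand of $E_\C$, and the total exceeds $4r$. If $m=2k\geq8$, then $2\binom{m-2}{k-1}>2m\geq4r$. If $m=2k=6$, the contribution is at least $12$ for $r=2$, and it is $20$ for $r=3$. All these cases are excluded. So $k\in\{1,m-1\}$, and $F\oplus F^*\subset E_\C$ has all the weights of $U_\C$.

\emph{Case $\g=\fsp(r,s)$.} Here $\nu(E)\leq8r=\nu(U)$. On $\fa$, the weights $\varepsilon_{2i-1}=\varepsilon_{2i}$, $i\leq r$, form a basis, and the other $\varepsilon_i$ vanish. If the highest weight of $F$ is in the root lattice, then all the $\pm\varepsilon_i\pm\varepsilon_j$, $i<j$, are weights of $F$. They contribute $r(8s-6)>8r$. So the highest weight is not in the root lattice. Then all the $\pm\varepsilon_i$ are weights of $F$, and $F$ is symplectic. It therefore occurs at least twice in the orthogonal module $E_\C$, which has all the weights of $U_\C$.

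\emph{Case $\g=\ff_4^{-20}$.} Here $\nu(E)\leq20$. If $F\not\simeq\Jo\otimes\C$, all roots are weights of $F$, and they contribute $2(8+7)=30$. So $F\simeq\Jo\otimes\C$. It occurs only once, since $\nu(\Jo)=18$.

In all cases, the invariant symmetric form of $U$ is unique up to a scalar, and has index $p_0+1$. This gives the last assertion.
\end{proof}

\begin{remark}\label{rem:split}
If $\g$ is split, $\nu(E)$ counts all non-zero weights. For $\fsl(m,\R)$, $m\geq5$, a non-zero Weyl orbit either has at least $\binom m2\geq2m$ elements, or has $m$ elements and differs from its opposite. By \eqref{eq:nu}, $i(\g)\geq m$, and $\R^m\oplus(\R^m)^*$ gives equality. For the split form of $E_8$, non-zero Weyl orbits have at least $240$ elements, and the Killing form has index $120$. So $i(\g)=120$.
\end{remark}

\subsection{Manifolds of optimal index}

\begin{proof}[Proof of Theorem \ref{thm:list}]
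Assume that $p\leq p_0$. Then \eqref{H} holds by Lemma \ref{lem:modules}. The same lemma, applied to $V$, gives $p=p_0$, $q\geq q_0$ and $V=U\oplus\R^{0,q-q_0}$. We are in case (I), with $C=Z\times\OO(q-q_0)$.

Since $p\geq3$, the space $\Sph^p\times\Sph^q$ is simply connected. By Theorem \ref{thm:complete}, $M=\Gamma\backslash(\Sph^p\times\Sph^q)$ for a finite subgroup $\Gamma<C$ which acts freely. The factor $\OO(q-q_0)$ fixes the isotropic rays of $U$. So $\Gamma$ projects injectively to $Z$, and has the stated form.

Conversely, $C$ preserves a splitting of $V$ into a negative definite and a positive definite subspace, the first one being contained in $U$. A scalar $z\neq1$ of $Z$ has no fixed point on the unit sphere $\Sph^p$ of the first subspace. So every group $\Gamma$ of the stated form acts freely, and it commutes with $G$.
\end{proof}

\subsection{CR actions of $F_4^{-20}$}

\begin{proof}[Proof of Corollary \ref{cor:CR}]
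The inclusion $\ff_4^{-20}\subset\su(10,16)$ gives an action on the hyperquadric of Levi signature $(9,15)$. Now suppose that there is an action with $\min(p,q)\leq8$.

The CR structure is a parabolic geometry modeled on $\su(p+1,q+1)$ \cite{CS}. If the action is not locally free, Theorem \ref{thm:parabolic} gives a non-trivial Hermitian module of index at most $9$. At most $18$ of its weights are non-zero on $\fa$. By the proof of Lemma \ref{lem:modules}, its non-trivial part is $\Jo\otimes\C$. But this module has Hermitian index $10$. So the action is locally free.

Let $\theta_x\in\g^*$ be the pull-back of a contact form at $x$, and $D_x=\Ker\theta_x$. Let $h_x:D_x\times D_x\to\C$ be the pull-back of the corresponding Hermitian Levi form. As $G$ preserves the contact distribution, $\operatorname{Im}h_x(X,Y)$ is a fixed non-zero multiple of $\theta_x([X,Y])$. Apply Lemma \ref{lem:borel} to $\R\theta_x$, and to the space of $\R$-bilinear maps $\g\times\g\to\C$ whose restriction to $D_x$ lies in $\R h_x$. We get a point $x$ at which $\R\theta_x$ and $\R h_x$ are $S$-invariant.

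Suppose that $h_x$ is zero or has a non-zero $\fa$-weight. As in Lemma \ref{lem:singular}, we find a subspace of $D_x$ which is isotropic for $\operatorname{Re}h_x$, of dimension at least $\dim\g_0+\dim\fn-1=36$. This is impossible, since the real part of the Levi form has index at most $16$. So $h_x$ is non-zero and $S$-fixed.

If $\theta_x\neq0$, it has a non-zero weight by Lemma \ref{lem:bounded}. The form $\operatorname{Im}h_x$ has the same weight, and it is non-zero because $\g$ has no subalgebra of codimension $1$. This is a contradiction. So $D_x=\g$, and $h_x$ is real and $G$-invariant. It is then a non-zero multiple of the Killing form, which has index $16$. The Levi form thus pulls back to a non-degenerate Hermitian form of index $16$ on $\g\otimes\C$. This contradicts $\min(p,q)\leq8$.
\end{proof}

\subsection{Limits of the statements}

\begin{remark}
For every $G$, conformal flatness fails in index $i(\g)+1$. We use a Hopf-type quotient, in the spirit of \cite{F2}. Let $E$ be a non-trivial orthogonal module of signature $(i(\g),b)$. On $\Sph^1\times((\R^3\times E)\setminus\{0\})$, with coordinates $(t,v,z_1,z_2,y)$, the metric
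\[
2\,dt\,dv+(z_1^2-z_2^2)\,dt^2+dz_1^2+dz_2^2+\langle dy,dy\rangle
\]
is Ricci-flat and not flat, so it is not conformally flat. The homothety $(t,v,z,y)\mapsto(t,4v,2z,2y)$ commutes with $G$, and the quotient is compact. In the intermediate index $i(\g)$, there are non-flat examples for $\SL(2,\R)$, such as the product of a compact quotient of this group with a flat $2$-torus. We do not determine the groups for which such examples exist.
\end{remark}

\begin{remark}
The hypothesis on $\rho$ in Theorem \ref{thm:complete} cannot be dropped. Let $m\geq5$, and consider the isotropic rays of $\R^m\oplus(\R^m)^*$ whose two components are non-zero. The quotient of this open set by $(w_1,w_2)\mapsto(2w_1,w_2/2)$ is a compact manifold of optimal index for $\SL(m,\R)$. Its fundamental group is infinite, so it is not covered by $\Sph^{m-1}\times\Sph^{m-1}$.
\end{remark}

\end{document}
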